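\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\def\Ex{{\mathbb E}}
\def\Pr{{\mathbb P}}
\def\ind{\mathbf 1}
\def\er{{\mathbb R}}
\def\ve{\varepsilon}
\def\Ent{\mathrm{Ent}}
\def\Var{\mathrm{Var}}
\def\LS{\mathrm{LS}}
\def\Zp{{\cal Z}_p}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{The infimum convolution conjecture for unconditional logarithmically concave vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the infimum convolution conjecture of Lata{\l}a and Wojtaszczyk, with a universal constant, for all unconditional log-concave vectors. Thus, in every norm and at every level of probability, Lipschitz functions of such a vector concentrate as well as linear ones.
\end{abstract}

\section{Introduction}

This paper shows that moments of linear functionals of an unconditional log-concave vector determine how its distribution concentrates. A random vector $X=(X_1,\ldots,X_n)$ is \emph{log-concave} if its law $\mu$ has a density $e^{-V}$ with $V$ convex, and \emph{unconditional} if $\mu$ is invariant under changes of signs of coordinates. It is \emph{isotropic} if it is centered with identity covariance. Put
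\[
\Lambda(\theta)=\log \Ex e^{\langle\theta,X\rangle},\qquad
\Lambda^*(u)=\sup_\theta\,(\langle\theta,u\rangle-\Lambda(\theta)),
\]
and let $\Zp$ be the convex body with the support function $\theta\mapsto\|\langle\theta,X\rangle\|_p$.

In \cite{LW} Lata{\l}a and Wojtaszczyk conjectured that every symmetric log-concave measure has Maurey's property $(\tau)$ \cite{M} with the cost $\Lambda^*(\cdot/C)$. This means that for bounded measurable $f$,
\begin{equation}
\label{IC}
\int e^{g}d\mu\int e^{-f}d\mu\leq 1,\quad\mbox{where } g(x)=\inf_z\Big(f(z)+\Lambda^*\Big(\frac{x-z}{C}\Big)\Big).
\end{equation}
Up to the value of $C$ no better convex cost is possible. The geometric side of the conjecture is the optimal concentration inequality
\begin{equation}
\label{CI}
\mu(A)\geq \frac12\ \Rightarrow\ \mu(A+C\Zp)\geq 1-e^{-p},\qquad p\geq 2.
\end{equation}
We prove \eqref{IC} and \eqref{CI} for all unconditional log-concave vectors. Both are derived from the estimate
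\begin{equation}
\label{MOM}
\|f(X)-\Ex f(X)\|_p\leq C\sup_{x}\|\langle\nabla f(x),X\rangle\|_p,\qquad p\geq 2,
\end{equation}
which holds for any Lipschitz function $f$. The moments on the right-hand side were computed, up to universal factors, by Lata{\l}a \cite{La2}. Without unconditionality the conjecture remains open.

The conjecture was known for product measures and uniform measures on $\ell_r^n$ balls \cite{LW}, and for rotationally invariant measures (see \cite{La3}). The model case is Talagrand's two level concentration for the exponential law \cite{T1}. For arbitrary log-concave measures Lata{\l}a and Nayar \cite{LN} obtained a constant equal to a power of $n$.

Several consequences of the conjecture were established recently. The Kannan--Lov\'asz--Simonovits (KLS) conjecture corresponds to $p=2$ in \eqref{MOM}. Mikulincer and Zadik \cite{MZ} proved it for unconditional vectors, removing the logarithm from Klartag's bound \cite{K1}, and the general case followed in \cite{BKL,SZ,BK}. The logarithmic Sobolev inequality for subgaussian log-concave measures was proved in \cite{O}. Zhang \cite{Z} showed that $(\Ex\|X\|^p)^{1/p}$ exceeds $\Ex\|X\|$ by at most a multiple of the weak $p$-th moment. These results concern either the Euclidean metric or moments of norms, while \eqref{MOM} covers all functions and all norms. Our proof uses none of them. In particular it gives another proof of the unconditional KLS theorem.

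In Section 2 we bound relative entropy by conditional expectations of the gradient of the log-density, given a noisy copy of the vector. This bound treats the coordinates of the gradient separately, and a coordinate supported on a rare event is quickly forgotten. In Section 3 we deduce a weighted logarithmic Sobolev inequality. In Section 4 we show that a measure has small entropy if the large coordinates of its gradient form a ``spread'' random set. In Section 5 we choose a transport cost which produces only gradients of this kind, and obtain \eqref{MOM}. Section 6 contains the proofs of \eqref{IC} and \eqref{CI}, and the consequences for the questions discussed in \cite{La2}.

\medskip

{\bf Notation.} We write $\|S\|_p=(\Ex|S|^p)^{1/p}$ for a random variable $S$, $|x|$ for the Euclidean norm and $B_q^n$ for the unit ball of $\ell_q^n$. The letter $C$ stands for universal constants, which may change from line to line. Numbered constants are universal and fixed. For $\nu=h\mu$ we put
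\[
H(\nu|\mu)=\Ent_\mu(h)=\int h\log h\,d\mu,\qquad I(\nu|\mu)=\int|\nabla\log h|^2d\nu,
\]
and $H(Z|\mu)$ is the relative entropy of the law of $Z$. The Shannon entropy of a discrete variable $J$ is $H(J)$. We often use the entropy inequality
\begin{equation}
\label{ent}
\int\phi\,d\nu\leq H(\nu|\mu)+\log\int e^{\phi}d\mu .
\end{equation}
A measure $\mu$ satisfies $\LS(\kappa)$ if $H(\cdot|\mu)\leq\kappa I(\cdot|\mu)$.

\section{Entropy and Gaussian noise}

In this section $Y$ is a random vector in $\er^n$ and $Y_t=Y+B_t$. Here $(B_t)$ is a standard Brownian motion, independent of $Y$ and of all variables given together with $Y$. The first lemma is Gross's argument \cite{Gr} applied to the heat flow; compare \cite{KO} for its second part.

\begin{lem}
\label{hyper}
Suppose that the law $\sigma$ of $Y$ satisfies $\LS(\kappa)$.

i) If a random variable $\zeta$ satisfies $\Pr(\zeta\neq0)\leq e^{-d}$, then
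\[
\|\Ex(\zeta|Y_t)\|_2^2\leq \exp\Big(-\frac{dt}{4\kappa+t}\Big)\|\zeta\|_2^2 .
\]

ii) For any $\nu$ we have $H(\nu_t|\sigma_t)\leq\frac{2\kappa}{2\kappa+t}H(\nu|\sigma)$, where the index $t$ denotes convolution with the law of $B_t$.
\end{lem}

\begin{proof}
By tensorization $\sigma_t$ satisfies $\LS(\kappa+t/2)$. Let $g$ be bounded and bounded away from zero, and let $g_t(Y_t)=\Ex(g(Y)|Y_t)$. Both $\sigma_t$ and $g_t\sigma_t$ solve the heat equation, so for smooth $\phi$,
\[
\frac{d}{dt}\int\phi(g_t)d\sigma_t=-\frac12\int\phi''(g_t)|\nabla g_t|^2d\sigma_t .
\]
Fix $r_0>1$ and put $r=r(t)=1+(r_0-1)(2\kappa+t)/(2\kappa)$. The derivative of $\log\|g_t\|_{L_r(\sigma_t)}$ has the sign of
\[
\frac{r'}{r^2}\Ent_{\sigma_t}(g_t^r)-\frac{r-1}{2}\int g_t^{r-2}|\nabla g_t|^2d\sigma_t\leq0 .
\]
Hence $\|g_t\|_{r(t)}\leq\|g\|_{r_0}$, and this extends to all $g\geq 0$. To get i) take $g(Y)=\Ex(|\zeta|\,|Y)$ and $r(t)=2$, and bound $\|g\|_{r_0}\leq\|\zeta\|_{r_0}$ by H\"older's inequality. Differentiation at $r_0=1$ gives ii) for bounded densities, and truncation gives the general case.
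\end{proof}

We call a probability measure $\sigma=e^{-U}dy$ \emph{regular} if $U$ is of class $C^2$ and, outside some ball, $U$ is of order $|y|^4$, $|\nabla U|$ is of order $|y|^3$ and $\nabla^2U=O(|y|^2)$. The constants involved here will not enter our estimates. If $\nu$ has Lebesgue density $\rho$, integration by parts with a cutoff gives
\begin{equation}
\label{ground}
I(\nu|\sigma)=\int\frac{|\nabla\rho|^2}{\rho}\,dy+\int(|\nabla U|^2-2\Delta U)\rho\,dy .
\end{equation}
Thus $1+I(\nu|\sigma)$ is of the same order as
\[
Q(\nu):=1+\int\frac{|\nabla\rho|^2}{\rho}\,dy+\int|y|^6\rho\,dy .
\]

The next identity is our main tool. It is based on F\"ollmer's drift \cite{F}, in the way Lehec \cite{Le} used it to prove functional inequalities. The coupling is a version of the parallel coupling of Klartag and Lehec \cite{KL}. Together with \eqref{pair} below, it is an entropic analogue of the $H^{-1}$ inequality of \cite{K1}.

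\begin{prop}
\label{identity}
Let $\sigma=e^{-U}dy$ be regular, $I(\nu|\sigma)<\infty$ and $T>0$. Let $Y$ have the law $\nu$ and $\xi=\nabla\log\frac{d\nu}{d\sigma}(Y)$. There are random vectors $b_t$, measurable with respect to ${\cal F}_t=\sigma(Y_r\colon t\leq r\leq T)$, such that $\|b\|^2:=\Ex\int_0^T|b_t|^2dt<\infty$ and the following holds. For $D=\int_0^Tb_t\,dt$ and $\tilde Y=Y-D$ we have $H(\tilde Y|\sigma)\leq H(\nu|\sigma)$ and
\begin{equation}
\label{id}
H(\nu|\sigma)-H(\nu_T|\sigma_T)+\frac12\|b\|^2+\Ex\Gamma=\Ex\langle\xi,D\rangle,
\end{equation}
where $\Gamma=U(\tilde Y)-U(Y)-\langle\nabla U(Y),\tilde Y-Y\rangle$.
\end{prop}

\begin{proof}
We identify measures with their densities. By \eqref{ground} the vectors $S=\nabla\log\nu(Y)$ and $\nabla U(Y)$ are square integrable. We have
\[
S_t:=\nabla\log\nu_t(Y_t)=\Ex(S|{\cal F}_t),
\]
and time reversal \cite{F} gives
\[
Y_t=Y_T+\int_t^TS_r\,dr+W_{T-t},
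\]
where $W$ is a Brownian motion for the filtration $({\cal F}_{T-r})_r$, independent of $Y_T$. Solve, with the same $W$, the equation
\[
\tilde Y_t=Y_T+\int_t^T\tilde S_r\,dr+W_{T-t},\qquad \tilde S_r=\nabla\log\sigma_r(\tilde Y_r).
\]
Given $Y_T=z$, it describes the Brownian motion started at $z$ and weighted by the value of $e^{-U}/\sigma_T(z)$ at its endpoint. The drift is smooth for $r>0$, so the solution is pathwise unique and $\tilde Y_t$ is ${\cal F}_t$-measurable. Put $\tilde Y=\tilde Y_0$ and $b_t=S_t-\tilde S_t$. The Markov kernel from $Y_T$ to $\tilde Y$ sends $\sigma_T$ to $\sigma$, hence $H(\tilde Y|\sigma)\leq H(\nu_T|\sigma_T)\leq H(\nu|\sigma)$.

De Bruijn's identity and Girsanov's formula give, respectively,
\begin{align*}
\int\nu\log\nu-\int\nu_T\log\nu_T&=\frac12\Ex\int_0^T|S_t|^2dt,\\
-\Ex U(\tilde Y)-\Ex\log\sigma_T(Y_T)&=\frac12\Ex\int_0^T|\tilde S_t|^2dt .
\end{align*}
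All terms are finite, since $U$ is bounded from below and $|\log\sigma_T|$ grows at most quadratically. Therefore
\[
H(\nu|\sigma)-H(\nu_T|\sigma_T)=\frac12\Ex\int_0^T(|S_t|^2-|\tilde S_t|^2)dt+\Ex(U(Y)-U(\tilde Y)).
\]
Now $U(Y)-U(\tilde Y)=\langle\xi-S,D\rangle-\Gamma$ and $\Ex\langle S,D\rangle=\Ex\int_0^T\langle S_t,b_t\rangle dt$. It remains to use $|S_t|^2-|\tilde S_t|^2-2\langle S_t,b_t\rangle=-|b_t|^2$.
\end{proof}

Since $b_t$ is ${\cal F}_t$-measurable, any random vector $\zeta$ given together with $Y$ satisfies
\begin{equation}
\label{pair}
\Ex\langle\zeta,D\rangle\leq\|b\|\Big(\sum_{i=1}^n\int_0^T\|\Ex(\zeta_i|Y_t)\|_2^2\,dt\Big)^{1/2}
\leq\|b\|\,(T\,\Ex|\zeta|^2)^{1/2}.
\end{equation}
To apply Lemma \ref{hyper} here we need a logarithmic Sobolev inequality for $\nu$, and not only for $\sigma$. We get it by passing to an extremal measure. The fact that an extremizer inherits this inequality is also used in \cite{O}.

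\begin{lem}
\label{extremal}
Let $\sigma$ be regular and let $\nu=e^f\sigma$ be a probability measure, where $f$ is locally Lipschitz and $|\nabla f|=O(1+|y|)$. Let $\Phi=O(1+|y|^2)$ be measurable and $\kappa>0$. Then
\[
G(\nu')=H(\nu'|\nu)+\int\Phi\,d\nu'-\kappa I(\nu'|\nu)
\]
attains its maximum over probability measures with $I(\nu'|\sigma)<\infty$. Every maximizer satisfies $\LS(\kappa)$.
\end{lem}

\begin{proof}
By \eqref{ground}, $1+I(\nu'|\nu)$ is of order $Q(\nu')$. For the density $\rho$ of $\nu'$ we have $\int\rho\log\rho\leq\frac n2\log Q(\nu')$ by the Euclidean logarithmic Sobolev inequality. So the first two terms of $G$ are at most $O(Q^{2/3})$, and $Q$ is bounded along a maximizing sequence. By the Rellich and Sobolev theorems a subsequence of the densities converges in $L_1$ and is bounded in $L_q$ for some $q>1$. Its sixth moments are bounded too. Hence the first two terms of $G$ converge. Fisher information is lower semicontinuous, so the maximum is attained.

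Let $\nu'$ be a maximizer. Take a smooth density $g$ with respect to $\nu'$, bounded and bounded away from zero, with $I(g\nu'|\nu')<\infty$. Put $g_\ve=(1-\ve g)/(1-\ve)$. The mixed terms cancel in
\begin{align*}
0&\geq\ve G(g\nu')+(1-\ve)G(g_\ve\nu')-G(\nu')\\
&=\ve\big(H(g\nu'|\nu')-\kappa I(g\nu'|\nu')\big)+(1-\ve)\big(H(g_\ve\nu'|\nu')-\kappa I(g_\ve\nu'|\nu')\big).
\end{align*}
The last bracket is $O(\ve^2)$. Divide by $\ve$ and let $\ve\to0$.
\end{proof}

\section{A weighted logarithmic Sobolev inequality}

We need three classical estimates. If $X$ is isotropic, unconditional and log-concave, and $(\theta_i^*)$ is the nonincreasing rearrangement of $(|\theta_i|)$, then for $q\geq p\geq2$,
\begin{align}
\label{low}
\|\langle\theta,X\rangle\|_p&\geq\frac1C\Big(\sum_{i\leq p}\theta_i^*+\sqrt p\Big(\sum_{i>p}(\theta_i^*)^2\Big)^{1/2}\Big),\\
\label{up}
\|\langle\theta,X\rangle\|_p&\leq C\big(p\max_i|\theta_i|+\sqrt p\,|\theta|\big),\\
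\label{reg}
\|\langle\theta,X\rangle\|_q&\leq C\frac qp\|\langle\theta,X\rangle\|_p .
\end{align}
The first two follow from the results of Hitczenko \cite{H} and of Bobkov and Nazarov \cite{BN}; see \cite[Section 2]{La2}. The third is Borell's lemma.

Suppose that $r\geq1$, that $\theta$ has at most $Cr$ nonzero coordinates and that $\|\langle\theta,X\rangle\|_q\leq C(q+r)$ for all $q\geq2$. Then $\Ex\exp(\langle\theta,X\rangle/C)\leq e^{Cr}$. Summing over the signs of the coordinates and enlarging the constant, we get by Jensen's inequality
\begin{equation}
\label{abs}
\Ex\exp\Big(\frac1C\sum_i|\theta_iX_i|\Big)\leq2^r .
\end{equation}
By \eqref{up} this applies to the indicator of a set $J$, with $r=|J|$.

From now on, up to the proof of Theorem \ref{moments}, $X$ is unconditional with the law $\mu=e^{-V}dx$. We assume that $V$ is smooth and $\delta\,\mathrm{Id}\leq\nabla^2V\leq\delta^{-1}\mathrm{Id}$ for some $\delta>0$. We normalize $X$ so that all $\Var(X_i)$ are equal to a small universal constant, for which
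\begin{equation}
\label{norm}
\Ex\exp\Big(\sum_{i\in J}|X_i|\Big)\leq2^{|J|}\quad\mbox{for all }J\subset\{1,\ldots,n\}.
\end{equation}
Note that $\partial_iV(x)\geq\delta x_i$ for $x_i\geq0$.

\begin{lem}
\label{lsi}
Let $\sigma=e^{-U}dy$ be regular, with $U$ uniformly convex. Suppose that $\nabla^2U(y)\geq\mathrm{diag}((1+y_i^2)^{-1})$ and $\int\exp(\sum_{i\in J}y_i^2)d\sigma\leq3^{|J|}$ for all $J$. Then $\sigma$ satisfies $\LS(C)$.
\end{lem}

\begin{proof}
By the Bakry--\'Emery criterion the best constant $L$ in $\LS(L)$ is finite. Lemma \ref{extremal} gives a measure $\nu$ satisfying $\LS(L/2)$ and such that $H>LI/2$, where $H=H(\nu|\sigma)$ and $I=I(\nu|\sigma)$. Apply Proposition \ref{identity} with $T=2L$. By Lemma \ref{hyper} ii),
\begin{equation}
\label{lsi1}
\frac12H+\frac12\|b\|^2+\Ex\Gamma\leq\Ex\langle\xi,D\rangle .
\end{equation}
Let $A=\sqrt3e^{16}$ and
\[
E_i=\{|Y_i|>A\}\cup\{|\xi_i|>1/(10A)\},\qquad J=\{i\colon\Pr(E_i)>e^{-32}\}.
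\]
We split the right-hand side of \eqref{lsi1} into three parts.

We have $\Gamma\geq\sum_i\Gamma_i$, where
\[
\Gamma_i=\int_0^1\frac{(1-r)D_i^2}{1+(Y_i-rD_i)^2}\,dr .
\]
Outside $E_i$ we have $\Gamma_i\geq\frac1{10}\min\{D_i^2/A^2,|D_i|/A\}$, and so $\xi_iD_i\leq\Gamma_i+3A^2\xi_i^2$. Thus
\[
\sum_i\Ex\xi_iD_i\ind_{E_i^c}\leq\Ex\Gamma+CI .
\]

By \eqref{pair} and Lemma \ref{hyper} i),
\[
\sum_{i\notin J}\Ex\xi_iD_i\ind_{E_i}\leq\|b\|\Big(I\int_0^Te^{-8t/L}dt\Big)^{1/2}
\leq\frac12\|b\|^2+\frac{LI}{16}\leq\frac12\|b\|^2+\frac H8 .
\]

By \eqref{ent} both $\Ex\sum_{i\in J}Y_i^2$ and $\Ex\sum_{i\in J}\tilde Y_i^2$ are at most $H+2|J|$. Chebyshev's inequality yields
\[
e^{-32}|J|\leq A^{-2}(H+2|J|)+100A^2I,
\]
that is, $|J|\leq H+CI$. Hence
\[
\sum_{i\in J}\Ex|\xi_iD_i|\leq\big(I(12H+CI)\big)^{1/2}.
\]
Inserting the three bounds in \eqref{lsi1} we get $H\leq CI$, so $L\leq 2C$.
\end{proof}

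Square roots of coordinates were used in a similar context by Klartag \cite{K2}. Inequality \eqref{orthant} below could also be deduced from \cite{O}.

\begin{prop}
\label{weighted}
For any bounded Lipschitz function $g$,
\[
\Ent_\mu(g^2)\leq C{\cal E}(g),\quad\mbox{where }{\cal E}(g)=\Ex\sum_{i=1}^n(1+|X_i|)(\partial_ig(X))^2 .
\]
\end{prop}

\begin{proof}
For $0<\ve<1$ let $\ell_\ve(t)=-\log t$ for $t\geq\ve$, continued to $t<\ve$ by its second order Taylor polynomial at $\ve$. Consider the potential
\[
U_\ve(y)=V(y_1^2,\ldots,y_n^2)+\sum_i\ell_\ve(y_i)+\mathrm{const}.
\]
It is regular and $\nabla^2U_\ve\geq\mathrm{diag}(2\delta y_i^2+(1+y_i^2)^{-1})$. As $\ve\to0$, the density $e^{-U_\ve}$ tends to the density of $(\sqrt{|X_i|})_i$. By \eqref{norm} and dominated convergence, Lemma \ref{lsi} applies for small $\ve$. In the limit we get
\begin{equation}
\label{orthant}
\Ent_\mu(g^2)\leq C{\cal E}(g)\quad\mbox{if $g^2$ is even in each variable.}
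\end{equation}

A general $g$ may be written as $\sum_Jg_J$, where $g_J$ is odd in the variables from $J$ and even in the others. Then ${\cal E}(g)=\sum_J{\cal E}(g_J)$. Condition on $(|X_i|)_i$ and apply the logarithmic Sobolev inequality on the discrete cube \cite{Gr} to the signs. By subadditivity of $\Ent_\mu$ and \eqref{orthant},
\[
\Ent_\mu(g^2)\leq\Ent_\mu\Big(\sum_Jg_J^2\Big)+2\sum_J|J|\,\Ex g_J^2\leq C{\cal E}(g)+2\sum_J|J|\,\Ex g_J^2 .
\]
On each line parallel to a coordinate axis, $e^{-V}$ is a mixture of indicators of symmetric intervals. So Hardy's inequality gives $\Ex g_J^2X_i^{-2}\leq4\Ex(\partial_ig_J)^2$ for $i\in J$. On the other hand \eqref{ent}, \eqref{norm} and \eqref{orthant} give
\[
\Ex g_J^2\sum_{i\in J}|X_i|\leq C{\cal E}(g_J)+|J|\,\Ex g_J^2 .
\]
Since $|t|+4t^{-2}\geq3$, we obtain $|J|\,\Ex g_J^2\leq C{\cal E}(g_J)$.
\end{proof}

\section{Measures with spread gradients}

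Consider a countable set of \emph{marks} $a$ with weights $w_a\geq4$, and put $w(J)=\sum_{a\in J}w_a$. A random finite set $M$ of marks is \emph{spread} if
\[
\Pr(J\subset M)\leq e^{-w(J)}\quad\mbox{for every finite }J .
\]
This is a weighted form of a notion due to Talagrand \cite{T2}. The splitting in the first part of the next lemma is of the kind used in the study of sunflowers \cite{ALWZ}.

\begin{lem}
\label{spread}
i) If a random set $M$ takes finitely many values, then there is a random set $J\subset M$ such that $M\setminus J$ is spread and $H(J)\leq2\Ex w(J)$.

ii) Let $M$ be spread under $\Pr$, let $\Pr'$ be another probability and let
\[
S=\{a\colon\Pr'(a\in M)>e^{-w_a/2}\}.
\]
Then, under $\Pr'$,
\[
H(M\cap S)\leq\Ex'w(M\cap S)\leq4H(\Pr'|\Pr).
\]
\end{lem}

\begin{proof}
An event of probability $\pi$ has entropy at most $\pi\log(e/\pi)$.

i) Choose $J\subset M$, a function of $M$, which minimizes $H(J)-2\Ex w(J)$. The minimum is nonpositive. Suppose that $\pi=\Pr(N\subset M\setminus J)>e^{-w(N)}$ for some $N$. Adding $N$ to $J$ on this event increases $H(J)$ by less than $\pi(1+w(N))\leq2\pi w(N)$, which is a contradiction.

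ii) For a finite $S'\subset S$ put $m=\Ex'w(M\cap S')$. Then
\[
\Ex e^{w(M\cap S')/2}\leq\sum_{J\subset S'}e^{-w(J)/2}\leq\exp\Big(\sum_{a\in S'}\Pr'(a\in M)\Big)\leq e^{m/4}.
\]
So $m/2\leq H(\Pr'|\Pr)+m/4$ by \eqref{ent}, which gives the second inequality. The first one follows from subadditivity of entropy, since $1+w_a/2\leq w_a$.
\end{proof}

Fix $p\geq2$ and let $\Theta=\{\theta\colon\|\langle\theta,X\rangle\|_p\leq p\}$. This is an unconditional convex body, and by \eqref{low},
\begin{equation}
\label{size}
\sum_i\min\{|\theta_i|,\theta_i^2\}\leq Cp\quad\mbox{for }\theta\in\Theta .
\end{equation}
Fix also a large power of two $l_*$; no constant will depend on it. Our marks are the triples $a=(i,\beta,l)$ with
\[
1\leq i\leq n,\quad\beta\in\{\pm1,\pm2,\pm4,\ldots\},\quad l\in\{16,32,\ldots,l_*\},
\]
and their weights are $w_a=|\beta|l$. A set $M$ of marks is \emph{admissible} if its elements have distinct indices $i$ and $\sum_{(i,\beta,l)\in M}\beta e_i\in\Theta$. Admissible sets form a finite family ${\cal A}$, closed under taking subsets. By \eqref{size} we have $\sum_M|\beta|\leq Cp$ for $M\in{\cal A}$.

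By \eqref{reg} and \eqref{abs}, $\Ex\exp(\sum_M|\beta X_i|/C_1)\leq e^p$ for $M\in{\cal A}$. Hence for any random vector $Z$ and any random admissible set $J$,
\begin{equation}
\label{decouple}
\Ex\sum_{(i,\beta,l)\in J}|\beta Z_i|\leq C_1\big(p+H(Z|\mu)+H(J)\big).
\end{equation}
Indeed, we may apply \eqref{ent} conditionally on $J$, and conditioning increases the mean relative entropy by at most $H(J)$.

Let $K=16C_1$. Fix a smooth function $\chi$ with $\chi(t)=t$ on $[-1,1]$, $|\chi'|\leq1$ and $\chi'=0$ outside $[-2,2]$. For $M\in{\cal A}$ define
\[
F_M(x)=\sum_{(i,\beta,l)\in M}\beta Kl\,\chi\Big(\frac{x_i}{Kl}\Big).
\]

\begin{prop}
\label{key}
There is a universal $s_0\in(0,1)$ with the following property. Let $Z$ have the law $h\mu$, where $\log h$ is Lipschitz. Suppose that for some $0<s\leq s_0$,
\[
\nabla\log h(Z)=s\,\Ex\big(\eta+\nabla F_M(Z)\,\big|\,Z\big),
\]
where $\eta$ is a random vector in $[-1,1]^n$ and $M$ is a spread random admissible set. Then
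\[
H(Z|\mu)\leq Cs^2(p+\Ex|\eta|^2).
\]
\end{prop}

\begin{proof}
We begin with a change of variables. For $R\geq1$ let $\psi(t)=\int_0^t\sqrt{R+r^2}\,dr$, so that
\begin{equation}
\label{psi}
t^2/2\leq|\psi(t)|\leq\psi'(t)^2\leq R+2|\psi(t)| .
\end{equation}
We apply $\psi$ to vectors coordinatewise. The law $\sigma$ of $\psi^{-1}(X)$ is regular, with the potential
\[
U(y)=V(\psi(y))-\sum_i\log\psi'(y_i).
\]
The function $|\psi|$ is convex, and $V$ is convex, unconditional and nondecreasing in each variable on $\er_+^n$. So $V\circ\psi$ is convex and $\nabla^2U\geq-\mathrm{Id}/R$. Since $1+|\psi|\leq2\psi'^2$, Proposition \ref{weighted} shows that $\sigma$ satisfies $\LS(T/2)$ with a universal $T\geq1$ which does not depend on $R$. We take $R=2T$.

Let $Y=\psi^{-1}(Z)$ and let $\nu=(h\circ\psi)\sigma$ be its law. A measure $\nu'=g\nu$ defines a probability $\Pr'=g(Y)\Pr$, under which the conditional law of $(\eta,M)$ given $Y$ is unchanged. Put
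\[
H_1=H(\nu'|\sigma),\qquad H_2=H(\nu'|\nu)=H(\Pr'|\Pr),\qquad I=I(\nu'|\nu),
\]
and
\[
G(\nu')=2H_1-H_2-16TI-C_2s^2\,\Ex'|\eta|^2,
\]
where $C_2$ will be chosen at the end. Since $G(\nu)=2H(Z|\mu)-C_2s^2\Ex|\eta|^2$, it is enough to prove that $\max G\leq C_2s^2p$.

We have $2H_1-H_2=H_2+2\Ex'\log h(Z)$. So by Lemma \ref{extremal} there is a maximizer $\nu'$, and it satisfies $\LS(16T)$, whatever $C_2$ is. From now on we work under $\Pr'$. Apply Proposition \ref{identity} to $\nu'$ and $\sigma$. We have $\Ex'\Gamma\geq-\Ex'|D|^2/(2R)\geq-\|b\|^2/4$. By Lemma \ref{hyper} ii) and \eqref{pair},
\begin{equation}
\label{start}
\frac12H_1+\frac14\|b\|^2\leq\|b\|\sqrt{TI}+s\,\Ex'\langle\zeta^{(1)}+\zeta^{(2)},D\rangle,
\end{equation}
where
\[
\zeta^{(1)}_i=\psi'(Y_i)\eta_i,\qquad\zeta^{(2)}_i=\psi'(Y_i)\,\partial_iF_M(Z).
\]

We first record the gain on rare events. Let $d$ run over $16,32,\ldots$, and suppose that $\zeta_i=\sum_d\zeta_{i,d}$ with $\Pr'(\zeta_{i,d}\neq0)\leq e^{-d/4}$. Lemma \ref{hyper} i) gives
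\[
\int_0^T\|\Ex'(\zeta_i|Y_t)\|_2^2\,dt\leq\int_0^T\Big(\sum_de^{-dt/C}\|\zeta_{i,d}\|_2\Big)^2dt
\leq C\sum_{d,d'}\frac{\|\zeta_{i,d}\|_2\|\zeta_{i,d'}\|_2}{d+d'} .
\]
The symmetric matrix $(\sqrt{dd'}/(d+d'))$ has bounded row sums. So by \eqref{pair},
\begin{equation}
\label{rare}
\Ex'\langle\zeta,D\rangle\leq C\|b\|\Big(\sum_{i,d}\frac1d\,\Ex'\zeta_{i,d}^2\Big)^{1/2}.
\end{equation}

To estimate the term with $\zeta^{(1)}$ we use auxiliary marks $(i,d)$ of weight $d$. Let $N(x)=\{(i,d)\colon2d\leq|x_i|<4d\}$. By \eqref{norm} the set $N(X)$ is spread. Let $S_1$ consist of the pairs with $\Pr'((i,d)\in N(Z))>e^{-d/2}$. Lemma \ref{spread} ii), applied to $\mu$ and the law of $Z$ under $\Pr'$, gives $\Ex'w(N(Z)\cap S_1)\leq4H_1$. By \eqref{psi} we have $\psi'(Y_i)^2\leq Cd$ if $(i,d)\in N(Z)$, and $\psi'(Y_i)^2\leq C$ if $|Z_i|<32$.

Consider the part of $\zeta^{(1)}$ formed by the coordinates with $|Z_i|<32$ and by those with a mark in $S_1$. Its mean squared norm is at most $C(\Ex'|\eta|^2+H_1)$, and we apply \eqref{pair} to it. To the remaining part we apply \eqref{rare}, with $\zeta_{i,d}^2\leq Cd\eta_i^2\ind_{\{(i,d)\in N(Z)\}}$. Altogether
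\begin{equation}
\label{small}
\Ex'\langle\zeta^{(1)},D\rangle\leq C\|b\|(\Ex'|\eta|^2+H_1)^{1/2}.
\end{equation}

Now we turn to $\zeta^{(2)}$. If $\zeta^{(2)}_i\neq0$, then $M$ contains exactly one mark $(i,\beta,l)$, and $|Z_i|\leq2Kl$. By \eqref{psi} we then have
\begin{equation}
\label{local}
|\zeta^{(2)}_i|\leq C|\beta|\sqrt l,\qquad|Y_i|\leq C\sqrt l .
\end{equation}
Let $S=\{a\colon\Pr'(a\in M)>e^{-w_a/2}\}$. Put $\zeta_{i,d}=\zeta^{(2)}_i$ if $M\setminus S$ contains a mark with the index $i$ and the weight $d$, and $\zeta_{i,d}=0$ otherwise. There are at most $2\log_2d\leq e^{d/4}$ marks with a given index and weight, so $\Pr'(\zeta_{i,d}\neq0)\leq e^{-d/4}$. By \eqref{local},
\[
\sum_{i,d}\frac1d\,\zeta_{i,d}^2\leq C\sum_M|\beta|\leq Cp .
\]
Hence by \eqref{rare} the marks outside $S$ contribute at most $C\|b\|\sqrt p$ to $\Ex'\langle\zeta^{(2)},D\rangle$.

For the marks in $J=M\cap S$ we bound $D$ directly. By Lemma \ref{spread} ii), $H(J)\leq\Ex'w(J)\leq4H_2$. The vector $\tilde Z=\psi(\tilde Y)$ satisfies $H(\tilde Z|\mu)\leq H_1$, and $|D_i|\leq|Y_i|+(2|\tilde Z_i|)^{1/2}$. By \eqref{local}, the Cauchy--Schwarz inequality and \eqref{decouple}, these marks contribute at most
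\begin{align*}
C\,\Ex'\sum_J|\beta|\big(l+(l|\tilde Z_i|)^{1/2}\big)
&\leq C\,\Ex'w(J)+C\Big(\Ex'w(J)\;\Ex'\sum_J|\beta\tilde Z_i|\Big)^{1/2}\\
&\leq C\big(H_2(p+H_1+H_2)\big)^{1/2}.
\end{align*}

Insert these two bounds and \eqref{small} in \eqref{start}. The arithmetic-geometric mean inequality gives
\[
\frac12H_1\leq2TI+\frac18H_2+C_3s^2\big(p+\Ex'|\eta|^2+H_1+H_2\big),
\]
where $C_3$ does not depend on $C_2$. If $16C_3s_0^2\leq1$, we may multiply by $8$ and get
\[
\frac72H_1\leq16TI+\frac32H_2+8C_3s^2(p+\Ex'|\eta|^2).
\]
Therefore $2H_1\leq16TI+H_2+8C_3s^2(p+\Ex'|\eta|^2)$. With $C_2=8C_3$ this says that $G(\nu')\leq C_2s^2p$.
\end{proof}

\section{Moments of Lipschitz functions}

Let $\|\cdot\|_{\Zp}$ be the norm with the unit ball $\Zp$, so that $p\|u\|_{\Zp}=\max_{\theta\in\Theta}\langle\theta,u\rangle$. We construct a coupling by minimizing the sum of an entropy and a transport cost, as in one step of the scheme of Jordan, Kinderlehrer and Otto \cite{JKO}. Then we let the weight of the cost tend to zero, as in Herbst's argument. The cost contains Lagrange multipliers which force its gradient to be spread.

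\begin{prop}
\label{transport}
If $p\geq2$ and $H(\nu|\mu)\leq p$, then there are random vectors $X'$ and $Z$ with the laws $\nu$ and $\mu$ such that $\Ex\|X'-Z\|_{\Zp}\leq C$.
\end{prop}

\begin{proof}
Let $\alpha(t)=\sqrt{1+t^2}-1$ and $\tau=1/|{\cal A}|$. Consider families $\lambda=(\lambda_J)$ of nonnegative numbers indexed by nonempty admissible sets, and put $\lambda(M)=\sum_{\emptyset\neq J\subset M}\lambda_J$. Define
\[
c_\lambda(x,z)=\sum_i\alpha(x_i-z_i)
+\tau\log\sum_{M\in{\cal A}}e^{(F_M(x)-F_M(z)-\lambda(M))/\tau}
+\sum_J\lambda_Je^{-w(J)} .
\]
All three terms are nonnegative, since $\emptyset\in{\cal A}$. For $0<s\leq s_0$ let
\[
m(s)=\min\big\{H(Z|\mu)+s\,\Ex c_\lambda(X',Z)\big\},
\]
where the minimum is over all $\lambda$ and all laws of $(X',Z)$ with the first marginal $\nu$. The functional is lower semicontinuous, and on its sublevel sets $\lambda$ is bounded and the laws are tight. So the minimum is attained. The choice $Z=X'$, $\lambda=0$ shows that $m(s)\leq p+1$.

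Fix a minimizer. Given $(X',Z)$, choose $M\in{\cal A}$ with probability proportional to $\exp((F_M(X')-F_M(Z)-\lambda(M))/\tau)$. The right derivative of the functional in $\lambda_J$ equals $s(e^{-w(J)}-\Pr(J\subset M))$. It is nonnegative, so $M$ is spread.

Next replace $Z$ by $Z+\ve v(Z)$, where $v$ is a smooth vector field with compact support. The derivative at $\ve=0$ vanishes, that is,
\[
\Ex\big(\langle\nabla V(Z),v(Z)\rangle-\mathrm{div}\,v(Z)\big)=s\,\Ex\langle\eta+\nabla F_M(Z),v(Z)\rangle,
\]
where $\eta_i=\alpha'(X_i'-Z_i)$. If $h\mu$ is the law of $Z$, this means that in the sense of distributions
\[
\nabla h(z)=s\,h(z)\,\Ex(\eta+\nabla F_M(Z)\,|\,Z=z).
\]
The conditional expectation is bounded. So the functions $\log(h+\ve)$ are Lipschitz uniformly in $\ve>0$. Hence $h>0$, $\log h$ is Lipschitz and Proposition \ref{key} applies. Since $\alpha'^2\leq2\alpha$, we have $\Ex|\eta|^2\leq2m(s)/s$ and
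\[
H(Z|\mu)\leq Cs^2\Big(p+\frac{m(s)}s\Big).
\]
Using the same $(X',Z,\lambda)$ as a competitor for $s/2$ we get
\[
p+\frac{m(s/2)}{s/2}\leq p+\frac{m(s)}s+\frac{H(Z|\mu)}s\leq(1+Cs)\Big(p+\frac{m(s)}s\Big).
\]
Thus $m(s)\leq Csp$ for $s=2^{-k}s_0$, $k=0,1,\ldots$. Along this sequence the minimizers satisfy $H(Z|\mu)\to0$ and $\Ex c_\lambda(X',Z)\leq Cp$. A limit point gives $\lambda$ and a coupling $(X',Z)$ of $\nu$ and $\mu$ with $\Ex c_\lambda(X',Z)\leq Cp$.

Put $u=X'-Z$. If $M$ is any spread random admissible set, then $\Ex\lambda(M)\leq\sum_J\lambda_Je^{-w(J)}$. So the definition of $c_\lambda$ gives
\begin{equation}
\label{cost}
\Ex\sum_i\alpha(u_i)\leq Cp,\qquad\Ex(F_M(X')-F_M(Z))\leq Cp .
\end{equation}

Choose a random $\theta\in\Theta$ with $\langle\theta,u\rangle=p\|u\|_{\Zp}$ and let $r_i=\max\{|X_i'|,|Z_i|\}$. If $|\theta_i|<1$, then $|\theta_iu_i|\leq\theta_i^2+3\alpha(u_i)$. By \eqref{size} and \eqref{cost} such coordinates contribute at most $Cp$ to $\Ex\langle\theta,u\rangle$. The coordinates with $r_i>Kl_*$ contribute at most
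\[
Cp\sum_i\Ex\big(|X_i'|\ind_{\{|X_i'|>Kl_*\}}+|Z_i|\ind_{\{|Z_i|>Kl_*\}}\big).
\]
This depends only on the marginals, so we may assume that $l_*$ was chosen to make it smaller than $p$.

To each of the remaining coordinates we assign a mark $(i,\beta,l)$. Here $|\theta_i|/2<|\beta|\leq|\theta_i|$, $\beta u_i\geq0$, and $l$ is the least allowed number with $Kl\geq r_i$. These marks form a random admissible set $M$, and it remains to show that $\Ex\sum_M|\beta u_i|\leq Cp$. Take $J\subset M$ from Lemma \ref{spread} i). By \eqref{cost},
\[
\Ex\sum_{M\setminus J}|\beta u_i|=\Ex(F_{M\setminus J}(X')-F_{M\setminus J}(Z))\leq Cp .
\]
Let $A=\Ex\sum_J|\beta|(|X_i'|+|Z_i|)$, which is finite. Since $l\leq16+2r_i/K$, we have
\[
H(J)\leq2\Ex w(J)\leq Cp+\frac{4A}K .
\]
By \eqref{decouple} and the choice of $K$,
\[
A\leq2C_1(2p+H(J))\leq Cp+\frac A2 .
\]
Hence $\Ex\sum_J|\beta u_i|\leq A\leq Cp$.
\end{proof}

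\begin{thm}
\label{moments}
Let $X$ be an unconditional log-concave vector in $\er^n$. Then for any Lipschitz function $f$ and any $p\geq2$,
\[
\|f(X)-\Ex f(X)\|_p\leq C\sup_x\|\langle\nabla f(x),X\rangle\|_p,
\]
where the supremum is over the points of differentiability of $f$.
\end{thm}

\begin{proof}
Convolve $\mu$ with a Gaussian measure of covariance $\ve\,\mathrm{Id}$, multiply by $e^{-\ve|x|^2}$ and normalize. These measures are unconditional, their potentials have Hessians bounded from above and away from zero, and they converge to $\mu$ with all moments as $\ve\to0$. The assertion is also invariant under diagonal linear maps. So we may make the assumptions of Section 3.

The supremum is the Lipschitz constant of $f$ with respect to $\|\cdot\|_{\Zp}$, and we assume that it equals one. For $q\geq p$, by \eqref{reg}, $f$ is $Cq/p$-Lipschitz with respect to $\|\cdot\|_{{\cal Z}_q}$. If $\mu(A)\geq e^{-q}$, then $H(\mu(\cdot|A)\,|\,\mu)\leq q$, and Proposition \ref{transport} gives
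\[
|\Ex(f(X)\,|\,X\in A)-\Ex f(X)|\leq Cq/p .
\]
Applying this to level sets of $f$ we get
\[
\Pr(|f(X)-\Ex f(X)|>Cq/p)\leq2e^{-q}\quad\mbox{for }q\geq p,
\]
and it remains to integrate.
\end{proof}

\section{Infimum convolution and its consequences}

\begin{cor}
\label{sets}
Let $\mu$ be unconditional and log-concave, and let $p\geq2$. If $\mu(A)\geq e^{-p}$ and $\mu(A')\geq e^{-p}$, then $A+C_4\Zp$ intersects $A'$. In particular \eqref{CI} holds.
\end{cor}

\begin{proof}
Let $f$ be the distance to $A$ in the norm $\|\cdot\|_{\Zp}$. By Theorem \ref{moments} and Chebyshev's inequality, $\mu(|f-\int f\,d\mu|>C)<e^{-p}$. So both $A$ and $A'$ contain points at which $|f-\int f\,d\mu|\leq C$, and $f\leq2C$ somewhere on $A'$.
\end{proof}

Products of unconditional log-concave measures belong to the same class. Therefore we may pass from sets to property $(\tau)$ by tensorization, as in Gozlan's work \cite{Go}.

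\begin{thm}
\label{main}
Every unconditional log-concave measure on $\er^n$ satisfies the infimum convolution inequality \eqref{IC} with a universal constant.
\end{thm}

\begin{proof}
First we recall why, for any symmetric vector $X$,
\begin{equation}
\label{level}
\Lambda^*(u/2)\leq p\quad\mbox{for }u\in\Zp,\ p\geq2 .
\end{equation}
If $\|\langle\theta,X\rangle\|_p=p$, then $\Lambda(\theta)\geq p-\log2\geq p/2$, because $e^t\geq(et/p)^p$ for $t\geq0$. By convexity $\Lambda(\theta)\geq\frac12\|\langle\theta,X\rangle\|_p$ whenever $\|\langle\theta,X\rangle\|_p\geq p$. Since $\Lambda\geq0$, \eqref{level} follows.

Let $f$ and $g$ be as in \eqref{IC}, with $C=2C_4$. Both are bounded. Let $\nu$ and $\nu'$ be the probability measures proportional to $e^{-f}\mu$ and $e^g\mu$. Fix $\ve>0$ and define subsets of $(\er^n)^N$ by
\begin{align*}
A&=\Big\{z\colon\frac1N\sum_{k\leq N}f(z_k)\leq\int f\,d\nu+\ve\Big\},\\
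A'&=\Big\{x\colon\frac1N\sum_{k\leq N}g(x_k)\geq\int g\,d\nu'-\ve\Big\}.
\end{align*}
Put $p=N(H(\nu|\mu)+H(\nu'|\mu)+\ve)$. By the law of large numbers for $\nu$ and $\nu'$, both sets have $\mu^{\otimes N}$-measure at least $e^{-p}$ for large $N$. Corollary \ref{sets} and \eqref{level}, applied to $\mu^{\otimes N}$, give $z\in A$ and $x\in A'$ such that
\[
\sum_{k\leq N}(g(x_k)-f(z_k))\leq\sum_{k\leq N}\Lambda^*\Big(\frac{x_k-z_k}{2C_4}\Big)\leq p .
\]
Divide by $N$ and let $\ve\to0$. We obtain
\[
\log\int e^gd\mu+\log\int e^{-f}d\mu=\int g\,d\nu'-H(\nu'|\mu)-\int f\,d\nu-H(\nu|\mu)\leq0 . \qedhere
\]
\end{proof}

Theorem \ref{moments} applied to a norm gives the centered comparison of weak and strong moments asked for in \cite{LW}. For unconditional vectors it strengthens the inequality conjectured in \cite{La1,La2} and proved in \cite{Z}, which does not control the fluctuations of the norm.

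\begin{cor}
Let $X$ be unconditional and log-concave, let $v_1,\ldots,v_n$ be vectors in a normed space and $S=\sum_iv_iX_i$. Then for $p\geq2$,
\[
\Big(\Ex\big|\|S\|-\Ex\|S\|\big|^p\Big)^{1/p}\leq C\sup_{\|\varphi\|_*\leq1}\big(\Ex|\varphi(S)|^p\big)^{1/p}.
\]
\end{cor}

In \cite{La2} moments of linear functionals were compared with $\gamma_p=\|{\cal N}(0,1)\|_p$. The error was of order $p^{5/2}\|a\|_\infty$ or $p^{3/2}\log n\,\|a\|_\infty$ in general, and of order $p\|a\|_\infty$ under the assumption of two level concentration. This assumption is always satisfied.

\begin{cor}
Let $X$ be isotropic, unconditional and log-concave. If $\Pr(X\in A)\geq1/2$, then
\[
\Pr\big(X\in A+\sqrt tB_2^n+tB_1^n\big)\geq1-e^{-t/C}\quad\mbox{for }t>0 .
\]
Moreover, for $a\in\er^n$ and $p\geq2$,
\[
\Big|\Big\|\sum_{i=1}^na_iX_i\Big\|_p-\gamma_p|a|\Big|\leq Cp\max_i|a_i| .
\]
\end{cor}

\begin{proof}
By \eqref{up}, $\Zp\subset C(\sqrt pB_2^n+pB_1^n)$. So the first estimate follows from \eqref{CI} for large $t$, and it is trivial for small $t$. By \cite[Section 3]{La2} it implies the upper bound for moments. The lower bound is proved there for all isotropic unconditional log-concave vectors.
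\end{proof}

{\bf Remark.} Inequalities \eqref{IC}, \eqref{CI} and \eqref{MOM} are preserved by linear maps. So they hold, with the same constants, for all linear images of unconditional log-concave vectors. This includes marginals on arbitrary subspaces, and sums of any number of independent vectors, each unconditional in its own basis.

\begin{thebibliography}{99}

\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang, \emph{Improved bounds for the sunflower lemma}, Ann. of Math. 194 (2021), 795--815.

\bibitem{BK} K. Balasubramanian and S. Kasiviswanathan, \emph{A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures}, arXiv:2610.07728.

\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec, \emph{Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture}, arXiv:2610.05474.

\bibitem{BN} S. G. Bobkov and F. L. Nazarov, \emph{On convex bodies and log-concave probability measures with unconditional basis}, Lecture Notes in Math. 1807 (2003), 53--69.

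\bibitem{F} H. F\"ollmer, \emph{Time reversal on Wiener space}, Lecture Notes in Math. 1158 (1986), 119--129.

\bibitem{Go} N. Gozlan, \emph{A characterization of dimension free concentration in terms of transportation inequalities}, Ann. Probab. 37 (2009), 2480--2498.

\bibitem{Gr} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975), 1061--1083.

\bibitem{H} P. Hitczenko, \emph{Domination inequality for martingale transforms of a Rademacher sequence}, Israel J. Math. 84 (1993), 161--178.

\bibitem{JKO} R. Jordan, D. Kinderlehrer and F. Otto, \emph{The variational formulation of the Fokker--Planck equation}, SIAM J. Math. Anal. 29 (1998), 1--17.

\bibitem{K1} B. Klartag, \emph{A Berry--Esseen type inequality for convex bodies with an unconditional basis}, Probab. Theory Related Fields 145 (2009), 1--33.

\bibitem{K2} B. Klartag, \emph{Poincar\'e inequalities and moment maps}, Ann. Fac. Sci. Toulouse Math. 22 (2013), 1--41.

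\bibitem{KL} B. Klartag and J. Lehec, \emph{Thin-shell bounds via parallel coupling}, arXiv:2507.15495.

\bibitem{KO} B. Klartag and O. Ordentlich, \emph{The strong data processing inequality under the heat flow}, IEEE Trans. Inform. Theory 71 (2025).

\bibitem{La1} R. Lata{\l}a, \emph{Weak and strong moments of random vectors}, arXiv:1012.2703.

\bibitem{La2} R. Lata{\l}a, \emph{Moments of unconditional logarithmically concave vectors}, arXiv:1104.0373.

\bibitem{La3} R. Lata{\l}a, \emph{On some problems concerning log-concave random vectors}, in: Convexity and Concentration, IMA Vol. Math. Appl. 161, Springer, 2017, 525--539.

\bibitem{LN} R. Lata{\l}a and P. Nayar, \emph{Hadamard products and bounds on moments of random vectors}, Adv. Math. 375 (2020), 107414.

\bibitem{LW} R. Lata{\l}a and J. O. Wojtaszczyk, \emph{On the infimum convolution inequality}, Studia Math. 189 (2008), 147--187.

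\bibitem{Le} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013), 885--899.

\bibitem{M} B. Maurey, \emph{Some deviation inequalities}, Geom. Funct. Anal. 1 (1991), 188--197.

\bibitem{MZ} D. Mikulincer and I. Zadik, \emph{A dimension-free bound for isoperimetry of unconditional log-concave measures}, arXiv:2609.38295.

\bibitem{O} OpenAI, \emph{A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures}, preprint, September 2026, github.com/openai/math.

\bibitem{SZ} Z. Song and X. Zhang, \emph{An $O(1)$ bound for the KLS constant}, arXiv:2610.01447.

\bibitem{T1} M. Talagrand, \emph{A new isoperimetric inequality and the concentration of measure phenomenon}, Lecture Notes in Math. 1469 (1991), 94--124.

\bibitem{T2} M. Talagrand, \emph{Are many small sets explicitly small?}, Proc. 42nd ACM Symposium on Theory of Computing (2010), 13--36.

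\bibitem{Z} H. Zhang, \emph{Weak and strong moments of log-concave measures}, arXiv:2611.18867.

\end{thebibliography}

\end{document}
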